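\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}
\newtheorem{rk}{Remark}
\allowdisplaybreaks

\begin{document}

\title{\bf Gaussian Ergodic Limit and Exact Growth of Sobolev Norms for Stochastic NLS Equation with Conservative Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
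\maketitle

\begin{abstract}
We determine the long-time behavior of the one-dimensional cubic Schr\"odinger equation, focusing or defocusing, with real multiplicative Stratonovich noise and no damping. For every nonzero initial value in $H^1$, almost surely, the distribution of the charge over frequencies converges at scale $\sqrt t$ to a Gaussian law, and the $H^s$ norm is asymptotic to an explicit multiple of $t^{s/2}$ for $0\le s\le1$. For smooth periodic data and noise this holds for all $s\ge0$. Along a set of times of density one, the solution viewed at length scale $t^{-1/2}$ converges in distribution to a complex Gaussian process. Time averages of local observables therefore have an explicit limit, which depends on the initial value only through its charge. The ergodic limits of the finite difference approximation of Hong, Wang and Zhang converge to this limit as the mesh is refined. No smallness is assumed, and one Brownian motion is enough for the results on the continuous equation.
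\end{abstract}

\section{Introduction}

This paper concerns the stochastic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{model}
\left\{
\begin{aligned}
&du=\bi\big(\Delta u+\lambda|u|^2u\big)dt+\bi u\circ dW,\\
&u(t,0)=u(t,1)=0,\qquad u(0)=u_0\in H_0^1(0,1),
\end{aligned}
\right.
\end{equation}
where $\lambda\in\R$ and $W=\sum_{k\ge1}\sqrt{\eta_k}\,e_k\beta_k$. Here $e_k=\sqrt2\sin(k\pi x)$, and the $\beta_k$ are independent real Brownian motions for a filtration $(\cF_t)$. The numbers $\eta_k\ge0$ are not all zero and satisfy
\begin{equation}\label{eta}
\sum_{k\ge1}k^{2+2\ve}\eta_k<\infty\quad\text{for some }\ve\in(0,\tfrac12).
\end{equation}
The charge $M=\|u(t)\|_{L^2}^2$ is conserved. We assume $M>0$ and put $D=\pi^2\sum_kk^2\eta_k$.

Hong, Wang and Zhang \cite{HWZ} singled out the ergodicity of \eqref{model} as an open problem. They studied instead a finite dimensional approximation (FDA) with mesh size $h$, and approximated its ergodic limit by a multi-symplectic scheme. Their error analysis assumes \eqref{eta} with $\ve=\frac14$, and its constants depend on $h$. Two questions remain: do time averages converge for \eqref{model} itself, and does the discretization compute their limits?

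We answer both questions for local observables, by describing the solution at large times. First, almost surely as $t\to\infty$, we have the weak convergence of measures on $[0,\infty)$
\begin{equation}\label{r1}
\sum_{k\ge1}|\langle u(t),e_k\rangle|^2\,\delta_{k\pi/\sqrt t}\ \Longrightarrow\ M\sqrt{\frac2{\pi D}}\;e^{-\xi^2/(2D)}d\xi,
\end{equation}
and
\begin{equation}\label{r2}
t^{-s}\|(-\Delta)^{s/2}u(t)\|_{L^2}^2\ \longrightarrow\ M(2D)^s\,\frac{\Gamma(s+\frac12)}{\sqrt\pi},\qquad0\le s\le1
\end{equation}
(Theorem \ref{spec}). In particular no invariant probability measure lives on $H_0^1\setminus\{0\}$, so ergodicity has to be expressed through observables. Second, the solution becomes Gaussian in physical space (Theorem \ref{erg}). Fix the noise and choose $x$ uniformly in $(0,1)$. Almost surely, along times of density one, the function $z\mapsto u(t,x+z/\sqrt t)$ converges in distribution to the circular complex Gaussian process with covariance $Me^{-Dz^2/2}$. Moreover, for every continuous $F$ with $|F(w)|\le C(1+|w|^4)$,
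\begin{equation}\label{r3}
\lim_{T\to\infty}\frac1T\int_0^T\Big|\int_0^1F(u(t,x))dx-\bar F\Big|dt=0\quad\text{a.s.},\qquad
\bar F:=\frac1{\pi M}\int_\C F(w)e^{-|w|^2/M}dw.
\end{equation}
Third, the corresponding ergodic limits of the FDA converge to $\bar F$ as $h\to0$ (Theorem \ref{num}).

The ergodic theory of stochastic NLS equations has mostly been developed with damping and additive forcing; see \cite{DO}, the numerical study \cite{CHW}, and the recent papers \cite{CXZ,NP}. For linear equations with random time-dependent potentials, growth of Sobolev norms was obtained by Bourgain \cite{Bo99} and by Erdo\u{g}an, Killip and Schlag \cite{EKS}; see also \cite{HSS}. For nonlinear equations on tori, Duca and Nersesyan \cite{DN} proved that a class of random potentials makes nonzero solutions almost surely unbounded in regular Sobolev spaces, without a rate. Gaussian limits of the wave field were established for the linear It\^o--Schr\"odinger equation on $\R^d$ in weak coupling regimes, by Gu and Komorowski \cite{GK} with martingale methods and by Bal and Nair \cite{BN} with moment equations. Here the equation is nonlinear, all parameters are fixed, and the limits hold for almost every realization of the noise.

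The proof of \eqref{r1} uses integrability. The use of spectral invariants to control the distribution of charge over frequencies follows Killip, Vi\c san and Zhang \cite{KVZ} and Koch and Tataru \cite{KT}. Kuksin and Piatnitski \cite{KP} studied the effect of a small random force on such invariants for KdV. We take the Fourier transform of the Floquet discriminant in the spectral parameter. This gives a conserved correction of the autocorrelation of $u$, on which the noise acts explicitly. A positivity argument for its squared modulus shows that no Fourier mode, fixed or moving, can retain a part of the charge. Dispersion then averages out both the fluctuations and the inhomogeneity of the noise. For \eqref{r3} we show that $u(t,x)$ is close to a stochastic integral whose quadratic variation is almost deterministic.

Section 2 treats the spectrum and the Sobolev norms. Section 3 contains the Gaussian limit and the ergodic theorem, and Section 4 the convergence of the discrete ergodic limits. The a priori estimates are proved in Section 5.

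\section{Self-similar spectrum}

In this section we transfer the problem to the circle, construct the conserved quantities, and use them to find the limit of the spectrum.

\subsection{Equation on the circle}

Let $\T=\R/2\pi\mathbb Z$, with the measure $dx$ normalized to total mass one. We write $\|\cdot\|$ and $\|\cdot\|_p$ for the $L^2$ and $L^p$ norms, $v=\sum_jv_je^{\bi jx}$, and $\|\hat v\|_\infty=\sup_j|v_j|$. Consider
\begin{equation}\label{circle}
du=\bi\big(\Delta u+\lambda|u|^2u\big)dt+\bi\sum_{k\ge1}\phi_ku\circ d\beta_k,\qquad u(0)=u_0\in H^1(\T),\quad M=\|u_0\|^2>0.
\end{equation}
Throughout Sections 2, 3 and 5 the $\phi_k$ are real and satisfy, for some $\ve\in(0,\frac12)$,
\begin{align}
&\sum_k\big(\|\phi_k\|_{W^{1,\infty}}^2+\|\phi_k'\|_{H^\ve}^2\big)<\infty,\tag{A1}\\
&\sup_{a\in\R}\big|\{x:|\phi_1'(x)-a|\le r\}\big|\le Cr^\ve\quad\text{for all }r>0.\tag{A2}
\end{align}
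Condition (A2) holds for small $\ve$ if $\phi_1$ is analytic and not constant. Put
\[
c(x)=\frac12\sum_k\phi_k(x)^2,\qquad\bar c=\int c\,dx,\qquad D=\sum_k\|\phi_k'\|^2>0.
\]
The It\^o correction in \eqref{circle} is $-cu\,dt$. The equation has a unique global solution with continuous paths in $H^1$, and $\|u(t)\|^2=M$; see \cite{BD,CM} for this standard theory.

Equation \eqref{model} is a special case. If $u$ solves \eqref{model}, then the odd extension of $u(t/\pi^2,x/\pi)$ solves \eqref{circle} with coupling constant $\lambda/\pi^2$ and
\[
\phi_k(x)=\pi^{-1}\sqrt{2\eta_k}\,\sin(k|x|),\qquad|x|\le\pi.
\]
Multiplication by $\operatorname{sgn}x$ is bounded on $H^\ve(\T)$, so \eqref{eta} gives (A1). Every nonzero $\phi_k$ satisfies (A2), and we relabel one of them as $\phi_1$. The constant $D$ of the introduction is $\pi^4$ times the present one. Thus \eqref{r1}--\eqref{r3} follow from Theorems \ref{spec} and \ref{erg}, the latter with $\cO=(0,\pi)$.

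Let $\gamma_a$ denote the centered normal law on $\R$ with variance $a$.

\begin{tm}\label{spec}
The solution of \eqref{circle} has the following properties almost surely as $t\to\infty$.
\begin{itemize}
\item[(i)] The probability measures $M^{-1}\sum_j|u_j(t)|^2\delta_{j/\sqrt t}$ converge weakly to $\gamma_D$. In particular $\|\hat u(t)\|_\infty\to0$.
\item[(ii)] For every $s\in[0,1]$,
\[
t^{-s}\sum_j|j|^{2s}|u_j(t)|^2\to M\int|\xi|^{2s}d\gamma_D=M(2D)^s\,\frac{\Gamma(s+\frac12)}{\sqrt\pi}.
\]
\item[(iii)] If $u_0\in C^\infty(\T)$ and $\sum_k\|\phi_k\|_{C^m}^2<\infty$ for every $m$, then (ii) holds for every $s\ge0$.
\end{itemize}
\end{tm}

We need three lemmas, whose proofs are in the appendix. Constants $C$ may depend on $\lambda$, the noise and $u_0$, and may change from line to line. For an interval $I$ we write $L^p_I=L^p(I\times\T)$. When $\delta\le1$ and $2\pi/\delta$ is an integer, set $s_r=r\delta$ and
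\[
u^\delta(t)=e^{\bi(t-s_r)\Delta}u(s_r),\qquad s_r\le t<s_{r+1}.
\]

\begin{lm}\label{apriori}
For $t_0\ge0$, $p\ge1$ and $\delta\in(0,1]$,
\begin{gather}
\E\Big[\|u\|_{L^4_{[t_0,t_0+1]}}^p\Big|\cF_{t_0}\Big]\le C_p,\label{L4}\\
\E\Big[\sup_{t_0\le t\le t_0+\delta}\|u(t)-e^{\bi(t-t_0)\Delta}u(t_0)\|^2\Big|\cF_{t_0}\Big]\le C\delta^{1/4}.\label{short}
\end{gather}
If $2\pi/\delta$ and $t_0/\delta$ are integers, then also
\begin{equation}\label{frozen}
\E\Big[\|u-u^\delta\|_{L^4_{[t_0,t_0+2\pi]}}^4\Big|\cF_{t_0}\Big]\le C\delta.
\end{equation}
\end{lm}

The second lemma concerns free waves with small Fourier coefficients. With the renormalization of the cubic term used in \cite{Bo93}, define
\[
\cN(v)=\bi\lambda(|v|^2-2M)v-(c-\bar c)v.
\]

\begin{lm}\label{free}
Let $\|v\|^2=M$, let $I\subset[0,1]$ be an interval, and fix $\alpha\in\C$.
\begin{itemize}
\item[(i)] If $n\ne0$ and $|b_j|\le1$, then $\int_I\big|\sum_jb_jv_{j+n}\bar v_je^{-2\bi jnt}\big|^2dt\le C\|\hat v\|_\infty^2$.
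\item[(ii)] $\big|\int_I\|e^{\bi t\Delta}v\|_4^4\,dt-2M^2|I|\big|\le C\|\hat v\|_\infty$.
\item[(iii)] $\big\|\int_Ie^{\alpha t}e^{-\bi t\Delta}\cN(e^{\bi t\Delta}v)dt\big\|$ is bounded, and tends to zero as $\|\hat v\|_\infty\to0$, uniformly in $v$ and $I$.
\end{itemize}
\end{lm}

\begin{lm}\label{high}
Under the assumptions of Theorem \ref{spec}(iii), $\E\sup_{t\le T}\|u(t)\|_{H^m}^2\le C_mT^m$ for every integer $m\ge1$ and every $T\ge1$.
\end{lm}

\subsection{Conserved autocorrelation}

For $v\in L^2$ and $y\in\R$ set
\[
f_y(x)=v(x+y)\bar v(x),\qquad\cA_y(v)=\int f_y\,dx=\sum_j|v_j|^2e^{\bi jy}.
\]
For $0<y<2\pi$ define
\begin{equation}\label{Iy}
\cI_y(v)=\cA_y(v)+\sum_{n\ge2}\frac{(-\pi\lambda)^{n-1}}{n!}\int_{\substack{\ell_i>0\\ \ell_1+\dots+\ell_n=y}}\int_{\T^n}\chi(x,\ell)\prod_{i=1}^nf_{\ell_i}(x_i)\,dx\,d\ell_1\cdots d\ell_{n-1}.
\end{equation}
Here $\chi(x,\ell)$ is one if the arcs $[x_i,x_i+\ell_i]$ are pairwise disjoint, and zero otherwise. The $n$-th term comes from a $2n$-linear form on $L^2$ of norm at most $(\pi|\lambda|y)^{n-1}/(n!(n-1)!)$. Hence $\cI_y$ is smooth on $L^2$, with derivatives bounded on bounded sets.

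\begin{prop}\label{cons}
Each $\cI_y$ is constant along smooth periodic solutions of $v_t=\bi(v_{xx}+\lambda|v|^2v)$.
\end{prop}

\begin{proof}
The case $\lambda=0$ is clear. Otherwise put $w=-\lambda\bar v/2$ and consider the Zakharov--Shabat pair \cite{ZS,FT}
\[
\mathsf U=\begin{pmatrix}-\bi z&v\\w&\bi z\end{pmatrix},\qquad
\mathsf V=\begin{pmatrix}-2\bi z^2-\bi vw&2zv+\bi v_x\\2zw-\bi w_x&2\bi z^2+\bi vw\end{pmatrix}.
\]
The equation gives $\mathsf U_t-\mathsf V_x+[\mathsf U,\mathsf V]=0$. So the trace of the monodromy matrix of $\psi_x=\mathsf U\psi$ over one period is conserved, for each $z\in\R$.

Expand this matrix in powers of the off-diagonal part of $\mathsf U$. Its trace is a sum over closed paths from $\T$ to the two states $\{1,2\}$. The two constant paths give $2\cos2\pi z$. Any other path is in state 2 on $n\ge1$ disjoint arcs $[x_i,x_i+\ell_i]$, of total length $y$, and has weight
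\[
e^{2\bi z(y-\pi)}\prod_iw(x_i)v(x_i+\ell_i).
\]
Labelling the arcs gives a factor $1/n!$, and normalizing $dx$ gives $(2\pi)^n$. The trace is therefore
\[
2\cos2\pi z-\pi\lambda\int_0^{2\pi}e^{2\bi z(y-\pi)}\cI_y(v)\,dy.
\]
For continuous $v$, the function $y\mapsto\cI_y(v)$ is bounded and continuous. Uniqueness of the Fourier transform finishes the proof.
\end{proof}

For a functional $F$ let $X_kF(v)=\frac d{ds}F(e^{\bi s\phi_k}v)|_{s=0}$. Suppose that $F$ is smooth on $H^m$, $m\ge1$, with derivatives bounded on bounded sets, and is conserved by the deterministic equation. Then, as long as $u$ stays in $H^m$,
\begin{equation}\label{ito}
dF(u)=\frac12\sum_kX_k^2F(u)\,dt+\sum_kX_kF(u)\,d\beta_k.
\end{equation}
To see this, apply It\^o's formula to $F(\Pi_Nu)$, where $\Pi_N$ is the projection on $|j|\le N$. By conservation, the deterministic part of the equation contributes
\[
F'(\Pi_Nu)\big[\bi\lambda\big(\Pi_N(|u|^2u)-|\Pi_Nu|^2\Pi_Nu\big)\big].
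\]
This tends to zero because $H^m$ is an algebra, and the other terms converge to those in \eqref{ito}.

Write $\delta_y\phi=\phi(\cdot+y)-\phi$. Replacing $v$ by $e^{\bi s\phi_k}v$ multiplies the integrand in \eqref{Iy} by $\exp(\bi s\sum_i\delta_{\ell_i}\phi_k(x_i))$, and $|\sum_i\delta_{\ell_i}\phi_k(x_i)|\le y\|\phi_k'\|_\infty$. Hence, for $\|v\|^2=M$, $0<y\le1$ and $q=0,1,2$,
\begin{equation}\label{corr}
X_k^q\cA_y=\int(\bi\delta_y\phi_k)^qf_y\,dx,\qquad|X_k^q(\cI_y-\cA_y)|\le Cy^{q+1}\|\phi_k'\|_\infty^q.
\end{equation}

\subsection{Delocalization and averaging}

From now on $f_y$, $\cA_y$ and $\cI_y$ are evaluated at $u(t)$.

\begin{prop}\label{deloc}
With $\theta_0=\ve^2/64$, we have $\E\int_0^T\|\hat u(t)\|_\infty^2dt\le CT^{1-\theta_0}$ for all $T\ge1$.
\end{prop}

\begin{proof}
On $\T^2$ define
\[
\Psi(x,x')=u(x)u(x'),\qquad b_k(x,x')=\phi_k'(x)-\phi_k'(x'),\qquad\tau_yG(x,x')=G(x+y,x'-y).
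\]
Then $|\cA_y|^2=\langle\tau_y\Psi,\Psi\rangle$, and
\begin{equation}\label{bk}
\|\tau_yb_k-b_k\|_{L^2(\T^2)}\le C|y|^\ve\|\phi_k'\|_{H^\ve}.
\end{equation}

\textbf{Step 1. Drift of $|\cI_y|^2$.} Let $0<y\le1$. Replacing $u$ by $e^{\bi s\phi_k}u$ multiplies $(\tau_y\Psi)\bar\Psi$ by $e^{\bi syb_k^y}$, where $b_k^y=y^{-1}\int_0^y\tau_zb_k\,dz$. Thus
\[
X_k^2|\cA_y|^2=-y^2\iint(b_k^y)^2(\tau_y\Psi)\bar\Psi\,dx\,dx'.
\]
By \eqref{bk}, the function $(b_k^y)^2-b_k\tau_yb_k$ has $L^2$ norm at most $Cy^\ve\|\phi_k'\|_\infty\|\phi_k'\|_{H^\ve}$. Also $\|(\tau_y\Psi)\bar\Psi\|_{L^2}\le\|u\|_4^4$. Together with \eqref{corr} this gives
\[
\sum_kX_k^2|\cI_y|^2=-y^2\Big(\Xi_y+O\big(y^\ve(1+\|u\|_4^4)\big)\Big),\qquad
\Xi_y:=\sum_k\Re\langle\tau_y(b_k\Psi),b_k\Psi\rangle.
\]
The quantities $\cI_y$, $\Xi_y$ and $\sum_k|X_k\cI_y|^2$ are bounded. Apply \eqref{ito} to $|\cI_y|^2$, take expectations and use \eqref{L4}. We obtain
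\begin{equation}\label{Xi}
\Big|\E\int_0^T\Xi_y\,dt\Big|\le C\big(\min(y^{-2},T)+y^\ve T\big).
\end{equation}

\textbf{Step 2. Positivity.} Let $\ell=T^{-1/4}$ and $P_\ell=\ell^{-1}\int_0^\ell\tau_z\,dz$. Since $\tau_z$ is a unitary group,
\[
\sum_k\|P_\ell(b_k\Psi)\|^2=\frac2{\ell^2}\int_0^\ell(\ell-y)\,\Xi_y\,dy.
\]
We keep only $b:=b_1$ on the left. By \eqref{Xi},
\begin{equation}\label{pos}
\E\int_0^T\|P_\ell(b\Psi)\|^2dt\le C\big(\ell^{-1}T^{1/2}+\ell^\ve T\big)\le CT^{1-\ve/4}.
\end{equation}

\textbf{Step 3. Recovery of the Fourier coefficients.} For $r\in(0,1]$ let $g=b/(b^2+r^2)$. The function $\Theta_j=e^{\bi j(x+x')}$ is invariant under $\tau_z$, and $u_j^2=\langle\Psi,\Theta_j\rangle$. Therefore
\[
u_j^2=\Big\langle\Psi,\frac{r^2}{b^2+r^2}\Theta_j\Big\rangle+\langle P_\ell(b\Psi),g\Theta_j\rangle+\langle b\Psi,(g-P_\ell^*g)\Theta_j\rangle.
\]
By (A2), the first term is at most $M(|\{|b|\le\sqrt r\}|^{1/2}+r)\le Cr^{\ve/4}$ in modulus. We have $|g|\le r^{-1}$, and $g$ is an $r^{-2}$-Lipschitz function of $b$. So \eqref{bk} yields
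\[
\|\hat u\|_\infty^2\le C\big(r^{\ve/4}+r^{-1}\|P_\ell(b\Psi)\|+r^{-2}\ell^\ve\big).
\]
Take $r=T^{-\ve/16}$, integrate, and use \eqref{pos} and the Cauchy--Schwarz inequality.
\end{proof}

We next show that $f_y$ is close to its spatial mean at most times. Let $\rho_y=\|f_y-\cA_y\|_{H^{-\ve}}$.

\begin{prop}\label{aver}
There is $\theta\in(0,\ve/2]$ such that $\E\int_0^T\rho_y^2\,dt\le CT^{1-2\theta}$ for all $T\ge1$ and $y\in\R$.
\end{prop}

\begin{proof}
The $n$-th Fourier coefficient of $f_y$ is $f_{y,n}=\sum_je^{\bi(j+n)y}u_{j+n}\bar u_j$. Let $n\neq0$ and compare $u$ with a free wave on $[t_0,t_0+\delta]$. By \eqref{short} and Lemma \ref{free}(i),
\[
\E\int_{t_0}^{t_0+\delta}|f_{y,n}|^2dt\le C\big(\delta^{5/4}+\E\|\hat u(t_0)\|_\infty^2\big).
\]
Integrate over $t_0\in[0,T]$, divide by $\delta$, and take $\delta=T^{-\theta_0/2}$. Proposition \ref{deloc} and $|f_{y,n}|\le M$ give
\[
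\E\int_0^T|f_{y,n}|^2dt\le C\big(\delta+\delta^{1/4}T+\delta^{-1}T^{1-\theta_0}\big)\le CT^{1-\theta_0/8}.
\]
Finally $\rho_y^2\le\sum_{0<|n|\le R}|f_{y,n}|^2+R^{-2\ve}\|u\|_4^4$. Choose $R=T^{\theta_0/16}$ and use \eqref{L4}.
\end{proof}

\subsection{Gaussian spectrum and Sobolev norms}

We keep the exponent $\theta$ of Proposition \ref{aver}.

\begin{prop}\label{auto}
For all $T\ge1$ and $z\in\R$,
\[
\E\sup_{t\le T}\Big|\cA_{z/\sqrt T}(u(t))-Me^{-Dz^2t/(2T)}\Big|\le C(1+|z|)^3T^{-\theta}.
\]
\end{prop}

\begin{proof}
Since $\cA_{-y}=\overline{\cA_y}$ and $|\cA_y|\le M$, we may assume $0<y:=z/\sqrt T\le1$. Let $a_y=\sum_k(\delta_y\phi_k)^2$. Condition (A1) and the inequality $\|g^2\|_{H^\ve}\le C\|g\|_\infty\|g\|_{H^\ve}$ give
\[
\sum_k\|\delta_y\phi_k\|_{H^\ve}^2+\|a_y\|_{H^\ve}\le Cy^2,\qquad\int a_y\,dx=Dy^2+O(y^{2+\ve}).
\]
Moreover $\int\delta_y\phi_k\,dx=0$. Insert $f_y=\cA_y+(f_y-\cA_y)$ in \eqref{corr} and use \eqref{ito}. This gives
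\begin{equation}\label{sde}
d\cI_y=-\tfrac12Dy^2\cI_y\,dt+y^2\alpha_y\,dt+y\,dN_y,
\end{equation}
where $|\alpha_y|\le C(\rho_y+y^\ve)$, and $N_y$ is a complex martingale starting at zero with $d[N_y,\bar N_y]\le C(\rho_y^2+y^2)dt$.

Solve this linear equation and integrate by parts. Then
\[
\sup_{t\le T}\big|\cI_y(u(t))-e^{-Dy^2t/2}\cI_y(u_0)\big|\le y^2\int_0^T|\alpha_y|dt+2y\sup_{t\le T}|N_y(t)|.
\]
By Doob's inequality and Proposition \ref{aver}, the right side has expectation at most
\[
Cy^2T(T^{-\theta}+y^\ve)+Cy\sqrt T(T^{-\theta}+y).
\]
It remains to use $|\cI_y-\cA_y|\le Cy$ and $|\cA_y(u_0)-M|\le y\sqrt M\|u_0'\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
\textbf{Step 1. Weak convergence.} Write $g\in C_c^\infty(\R)$ as $g(\xi)=\int\hat g(z)e^{\bi z\xi}dz$. Proposition \ref{auto} gives
\begin{equation}\label{test}
\E\sup_{t\le T}\Big|\sum_jg(j/\sqrt T)|u_j(t)|^2-M\int g\,d\gamma_{Dt/T}\Big|\le CT^{-\theta}\int|\hat g(z)|(1+|z|)^3dz.
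\end{equation}
By the Borel--Cantelli lemma, almost surely the supremum tends to zero along $T=2^n$, for all $g$ in a countable dense subset of $C_0(\R)$.

Given $t_m\to\infty$, choose powers of two $T_m$ with $t_m/T_m\in(\frac12,1]$. Along any subsequence on which $t_m/T_m\to a$, the probability measures $M^{-1}\sum_j|u_j(t_m)|^2\delta_{j/\sqrt{T_m}}$ converge vaguely, hence weakly, to $\gamma_{Da}$. Rescaling proves the convergence in (i). Since $\gamma_D$ has no atoms, $\|\hat u(t)\|_\infty\to0$.

\textbf{Step 2. Energy.} The energy $H=\|u_x\|^2-\frac\lambda2\|u\|_4^4$ satisfies \eqref{ito}, with drift
\[
\int\sum_k(\phi_k')^2|u|^2dx=DM+O(\rho_0).
\]
For $T\ge1$ set $\kappa=\theta/4$, $y=T^{-1/2-\kappa}$, and
\[
Z=H-2y^{-2}(M-\Re\cI_y),\qquad
\mathcal E=\sum_j\Big(j^2-\frac{2(1-\cos jy)}{y^2}\Big)|u_j|^2\ge0.
\]
By \eqref{sde}, the drift of $Z$ is $D(M-\Re\cI_y)+O(\rho_0+\rho_y+y^\ve)$. By Propositions \ref{aver} and \ref{auto}, the integral of its modulus over $[0,T]$ has expectation at most $CT^{1-2\kappa}$.

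Next, $Z=\mathcal E-\frac\lambda2\|u\|_4^4+O(y^{-1})$ by \eqref{corr}. The Gagliardo--Nirenberg inequality gives
\[
\|u\|_4^4\le C(1+\|u_x\|)\le C(y^{-1}+\sqrt{\mathcal E}).
\]
Hence $Z+Cy^{-1}\ge\mathcal E/2\ge0$ and $Z(0)\le Cy^{-1}$, where $y^{-1}\le T^{1-2\kappa}$. Let $\tau$ be the minimum of $T$ and the first time at which $\mathcal E\ge T^{1-\kappa}$. Optional stopping and Fatou's lemma give $\E\,\mathcal E(\tau)\le CT^{1-2\kappa}$. Thus
\[
\P\Big(\sup_{t\le T}\mathcal E>T^{1-\kappa}\Big)\le CT^{-\kappa}.
\]
On the other hand $\|u_x\|^2-\mathcal E=2y^{-2}(M-\Re\cA_y)$. Proposition \ref{auto}, with $z=T^{-\kappa}$, shows that
\[
\E\sup_{t\le T}\big|2y^{-2}(M-\Re\cA_y)-DMt\big|\le C\big(y^{-2}T^{-4\kappa}+y^2T^2\big)\le CT^{1-2\kappa}.
\]
The Borel--Cantelli lemma along $T=2^n$ now yields
\[
\|u_x(t)\|^2=DMt+O(t^{1-\kappa})\quad\text{a.s.}
\]
This is (ii) for $s=1$. For $s<1$, (ii) follows from (i), because the second moments of the measures in (i) stay bounded.

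\textbf{Step 3. Higher norms.} Let $m\ge1$ be an integer and $R\ge1$. Apply \eqref{test} to $g(\xi)=\xi^{2m}\chi(\xi/R)$, where $\chi\in C_c^\infty(\R;[0,1])$ equals one on $[-1,1]$. The right side is at most $CR^{2m}T^{-\theta}$. Removing the cutoff changes the sum by at most $R^{-2}T^{-m-1}\|u\|_{H^{m+1}}^2$, and the Gaussian integral by $O(R^{-2})$. By Lemma \ref{high},
\[
\E\sup_{t\le T}\Big|T^{-m}\|\partial_x^mu(t)\|^2-M\int\xi^{2m}d\gamma_{Dt/T}\Big|\le C\big(R^{2m}T^{-\theta}+R^{-2}\big).
\]
Take $R=T^{\theta/(2m+2)}$ and apply the Borel--Cantelli lemma again. All moments of the measures in (i) then stay bounded almost surely, and (iii) follows.
\end{proof}

\section{Gaussian ergodic limit}

We now turn to the values of the solution. Let $\cG$ be the continuous, centered, stationary complex Gaussian process on $\R$ with
\[
\E\,\cG(z)\overline{\cG(0)}=Me^{-Dz^2/2},\qquad\E\,\cG(z)\cG(0)=0.
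\]
Then $\bar F=\E F(\cG(0))$ in \eqref{r3}. Fix an arc $\cO\subset\T$ of positive length, possibly $\T$ itself. For a fixed realization of the noise, let $\nu_t$ be the law of the function $z\mapsto u(t,x+z/\sqrt t)$ when $x$ is uniform in $\cO$. It is a probability measure on $C(\R;\C)$, which carries the topology of locally uniform convergence. A set $\mathcal T\subset(0,\infty)$ has density one if $|\mathcal T\cap(0,T)|/T\to1$.

\begin{tm}\label{erg}
The solution of \eqref{circle} has the following properties almost surely.
\begin{itemize}
\item[(i)] There is a set of times of density one along which $\nu_t$ converges weakly to the law of $\cG$.
\item[(ii)] For every continuous $F:\C\to\R$ with $|F(w)|\le C(1+|w|^4)$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\Big|\frac1{|\cO|}\int_\cO F(u(t,x))dx-\bar F\Big|dt=0.
\]
\end{itemize}
The convergence in (ii) also holds in $L^1(\Omega)$.
\end{tm}

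\begin{proof}
Put $t_n=2\pi n$ and $\E_n=\E[\,\cdot\,|\cF_{t_n}]$. We use two standard facts.
\begin{itemize}
\item[(a)] If $Y_n$ is uniformly bounded and $Y_n\to0$ a.s., then $\E_n|Y_n|\to0$ a.s. Indeed, for each $N$ the upper limit is at most $\sup_{n\ge N}|Y_n|$, by martingale convergence.
\item[(b)] If $L$ is fixed, $Y_n$ is $\cF_{t_{n+L+1}}$-measurable and $\sup_n\E Y_n^2<\infty$, then $N^{-1}\sum_{n<N}(Y_n-\E_nY_n)\to0$ a.s. This is the strong law for martingale differences, applied to each residue class modulo $L+1$.
\end{itemize}

\textbf{Step 1. The fourth moment.} Let $Y_n=\int_{t_n}^{t_{n+1}}\|u\|_4^4dt$. By \eqref{L4} and \eqref{frozen}, replacing $u$ by $u^\delta$ changes $\E_nY_n$ by at most $C\delta^{1/4}$. Since $\|\hat u(t)\|_\infty\to0$ a.s., Lemma \ref{free}(ii) and (a) give $\limsup_n|\E_nY_n-4\pi M^2|\le C\delta^{1/4}$. Let $\delta\to0$ and use (b):
\begin{equation}\label{four}
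\frac1T\int_0^T\|u(t)\|_4^4\,dt\to2M^2=\E|\cG(0)|^4\quad\text{a.s.}
\end{equation}

\textbf{Step 2. Reduction to a stochastic integral.} In proving (i) we may assume $\int\phi_k\,dx=0$ for all $k$. Removing the means multiplies $u(t)$ by a phase independent of $x$, and the law of $\cG$ is invariant under such phases.

Fix finitely many $c_a\in\C$ and $z_a\in\R$. Put
\[
m(\xi)=\sum_ac_ae^{\bi z_a\xi},\qquad\sigma^2=M\int|m|^2d\gamma_D=\E\Big|\sum_ac_a\cG(z_a)\Big|^2.
\]
Let $\cM_t$ be the Fourier multiplier with symbol $m(j/\sqrt t)$, so that $\cM_tu(x)=\sum_ac_au(x+z_a/\sqrt t)$. Steps 2--4 will show that
\begin{equation}\label{goal}
\frac1T\int_0^T\Phi(t)dt\to0\quad\text{a.s.},\qquad
\Phi(t):=\Big|\int_\cO\big(e^{\bi\Re\cM_tu(t,x)}-e^{-\sigma^2/4}\big)dx\Big|.
\end{equation}

Let $\zeta\in(0,1)$. Choose an integer $L$ with $e^{-2\pi\bar cL}\le\zeta$. Let $\psi_k=\Pi_R\phi_k$ for $k\le R$ and $\psi_k=0$ for $k>R$, with $R$ so large that $\sum_k\|\phi_k-\psi_k\|_\infty^2\le\zeta^2$. Constants written $C\zeta$ or $C\zeta^{a}$ below do not depend on $L$, $R$ or $\delta$.

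Set $I_n=[t_{n+L},t_{n+L+1}]$, $\alpha=\bar c-2\bi\lambda M$ and $S(t)=e^{t(\bi\Delta-\alpha)}$. For $t\in I_n$,
\[
u(t)=S(t-t_n)u(t_n)+\int_{t_n}^tS(t-s)\cN(u(s))ds+\bi\sum_k\int_{t_n}^tS(t-s)\phi_ku(s)\,d\beta_k(s).
\]
Let $[t]$ be the last grid point $s_r\le t$, and define
\[
\tilde u(t)=\bi\sum_k\int_{t_n}^{[t]}S(t-s)\psi_ku^\delta(s)\,d\beta_k(s).
\]
The first term in the formula for $u(t)$ has norm at most $\zeta\sqrt M$. By the It\^o isometry and \eqref{short}, the third term differs from $\tilde u(t)$ by at most $C(\zeta+\delta^{1/8})$ in conditional $L^2$ norm.

In the second term we replace $u$ by $u^\delta$. We have
\[
|\cN(u)-\cN(u^\delta)|\le C(1+|u|^2+|u^\delta|^2)|u-u^\delta|.
\]
By the Strichartz estimate \eqref{str2} and Lemma \ref{apriori}, the error has conditional expectation at most $C_L\delta^{1/4}$. What remains is a sum over a bounded number of grid intervals. It tends to zero as $n\to\infty$, uniformly in $t\in I_n$, by Lemma \ref{free}(iii) and Theorem \ref{spec}(i).

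Finally, let $\cM=\cM_{t_n}$, with symbol $m_j=m(j/\sqrt{t_n})$. For $t\in I_n$ the quantity $\|(\cM_t-\cM)u(t)\|$ is bounded. It is also at most $C_Lt_n^{-3/2}\|u_x(t)\|$, which tends to zero by Theorem \ref{spec}(ii). Fix $\delta\le\zeta$ small enough. By (a),
\begin{equation}\label{approx}
\limsup_{n\to\infty}\E_n\int_{I_n}\|\cM_tu(t)-\cM\tilde u(t)\|\,dt\le C\zeta\quad\text{a.s.}
\end{equation}

\textbf{Step 3. Quadratic variation.} For fixed $t\in I_n$ and $x\in\T$, the number $Z_x=\cM\tilde u(t,x)$ is the terminal value of a stochastic integral in $s$. Let $[\cdot,\cdot]$ denote the complex bilinear bracket of such integrals at the terminal time. On $[s_r,s_{r+1})$ put $v=e^{-\bi s_r\Delta}u(s_r)$. The coefficient of $d\beta_k(s)$ is
\[
\bi e^{-\alpha(t-s)}\sum_{0<|p|\le R}\psi_{k,p}\sum_jm_{j+p}v_j\,e^{\bi(j+p)x-\bi(j+p)^2t}\,e^{\bi(2pj+p^2)s},
\]
where $\psi_{k,p}$ are the Fourier coefficients of $\psi_k$. The series converges absolutely since $v\in H^1$.

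It follows that $[Z_x,Z_{x'}]$ and $[Z_x,\bar Z_{x'}]$ are sums of a bounded number of terms, indexed by $(k,r,p,p')$. Each term is a bounded function of $t$ times a series
\[
B^\pm=\sum_{j,l}b_{jl}^\pm\,e^{\bi(j+p)x\pm\bi(l+p')x'}\,e^{-\bi((j+p)^2\pm(l+p')^2)t},
\]
with the sign $+$ for the first bracket and $-$ for the second. The coefficients do not depend on $(t,x,x')$. Integration in $s$ gives
\[
|b_{jl}^\pm|\le\frac{C|v_j||v_l|}{1+|2pj+p^2\pm(2p'l+p'^2)|}.
\]
Since $p\ne0$, summing first in $j$ yields $\sum_{j,l}|b_{jl}^\pm|^2\le C\|\hat v\|_\infty^2$. By Parseval's identity, $\|B^\pm\|_{L^2(dx\,dx')}\le C\|\hat v\|_\infty$ for each $t$.

On the diagonal $x'=x$ we use Parseval's identity on $I_n\times\T$ instead, as in Zygmund's argument \cite{Zy}. Recall that $|I_n|=2\pi$. The map $(a,a')\mapsto(a+a',a^2+a'^2)$ is at most two-to-one, and $(a,a')\mapsto(a-a',a^2-a'^2)$ is one-to-one for $a\ne a'$. Thus $B^+$, and the part of $B^-$ with $j+p\neq l+p'$, have norm at most $C\|\hat v\|_\infty$ in $L^2(I_n\times\T)$.

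If $j+p=l+p'$ and $p\ne p'$, the denominator in the bound for $b_{jl}^-$ is $1+|p-p'||2j+p-p'|$. These terms sum to $O(\|\hat v\|_\infty)$ by the Cauchy--Schwarz inequality. There remain the terms with $p=p'$ and $j=l$. Their total contribution to $[Z_x,\bar Z_x]$ is
\[
\sum_{t_n\le s_r<[t]}\int_{s_r}^{s_{r+1}}e^{-2\bar c(t-s)}ds\ \sum_{k,p}|\psi_{k,p}|^2\sum_j|m_{j+p}|^2|u_j(s_r)|^2.
\]
The innermost sum tends to $\sigma^2$ a.s., by Theorem \ref{spec}(i) and the uniform continuity of $m$. Moreover
\[
\sum_{k,p}|\psi_{k,p}|^2=2\bar c+O(\zeta),\qquad\int_{t_n}^{[t]}e^{-2\bar c(t-s)}ds=\frac1{2\bar c}+O(\zeta).
\]
Let $Y_x=\Re Z_x$, so that $[Y_x,Y_{x'}]=\frac12\Re([Z_x,\bar Z_{x'}]+[Z_x,Z_{x'}])$. Since $\|\hat v\|_\infty=\|\hat u(s_r)\|_\infty\to0$, fact (a) gives, almost surely,
\begin{equation}\label{bracket}
\limsup_{n\to\infty}\E_n\int_{I_n}\iint\Big(\big|[Y_x,Y_x]-\tfrac12\sigma^2\big|+\big|[Y_x,Y_{x'}]\big|\Big)dx\,dx'\,dt\le C\zeta.
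\end{equation}

\textbf{Step 4. Characteristic functions.} Let $Y$ be the terminal value of a real continuous martingale that vanishes at time $t_n$, and let $V=[Y,Y]$. For every constant $a\ge0$,
\begin{equation}\label{clt}
\big|\E_ne^{\bi Y}-e^{-a/2}\big|\le(\E_n|V-a|)^{1/2}.
\end{equation}
Indeed, by the Dambis--Dubins--Schwarz theorem \cite[Chapter V]{RY}, $Y=B_V$ for a Brownian motion $B$ independent of $\cF_{t_n}$, and $\E_n(B_V-B_a)^2=\E_n|V-a|$.

Expand $|\int_\cO(e^{\bi Y_x}-e^{-\sigma^2/4})dx|^2$ as a double integral. Apply \eqref{clt} to $Y_x-Y_{x'}$ with $a=\sigma^2$, and to $Y_x$ and $-Y_{x'}$ with $a=\sigma^2/2$. The main terms cancel. By \eqref{bracket} and Jensen's inequality,
\[
\limsup_{n\to\infty}\E_n\int_{I_n}\Big|\int_\cO\big(e^{\bi Y_x}-e^{-\sigma^2/4}\big)dx\Big|^2dt\le C\zeta^{1/2}.
\]
With \eqref{approx} we obtain $\limsup_n\E_n\int_{I_n}\Phi\,dt\le C\zeta^{1/4}$ a.s. By (b), $\limsup_TT^{-1}\int_0^T\Phi\,dt\le C\zeta^{1/4}$ a.s. Letting $\zeta\to0$ proves \eqref{goal}.

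\textbf{Step 5. Conclusion.} Let $\Phi_1,\Phi_2,\dots$ correspond to all choices of $c_a\in\mathbb Q+\bi\mathbb Q$ and $z_a\in\mathbb Q$. Almost surely $\sum_i2^{-i}\Phi_i$ tends to zero in time average, hence along a set of density one. For every $R>0$,
\[
\int_\T\|u(t,x+\cdot/\sqrt t)\|_{H^1(-R,R)}^2\,dx=2R\big(M+t^{-1}\|u_x(t)\|^2\big),
\]
which is a.s.\ bounded for $t\ge1$. So $(\nu_t)_{t\ge1}$ is a.s.\ tight. Along the set just found, every limit point has the finite dimensional distributions of $\cG$. This proves (i).

For bounded $F$, (ii) follows from (i). Let $\chi_R:\C\to[0,1]$ be continuous, compactly supported and equal to one for $|w|\le R$. Apply the bounded case on $\T$ to $|w|^4\chi_R(w)$, and subtract the result from \eqref{four}. This gives
\[
\lim_{R\to\infty}\lim_{T\to\infty}\frac1T\int_0^T\int_\T|u|^4(1-\chi_R(u))\,dx\,dt=0,
\]
and (ii) follows for general $F$. The time averages in (ii) are bounded in $L^2(\Omega)$ by \eqref{L4}, so they also converge in $L^1(\Omega)$.
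\end{proof}

\begin{rk}
Taking $F(w)=|w|^p$ shows that $\|u(t)\|_p^p\to\Gamma(1+p/2)M^{p/2}$ in time average, for $0<p\le4$. We do not claim that the exceptional times in Theorem \ref{erg}(i) can be removed. Theorem \ref{spec} holds without exceptional times. Its proof uses integrability, and so is restricted to the cubic equation in one dimension.
\end{rk}

\section{Approximation of ergodic limit}

We return to \eqref{model} and assume, as in \cite{HWZ}, that all $\eta_k$ are positive. For $h=1/(J+1)$ and $K\ge J$, the FDA of \cite{HWZ} is
\begin{equation}\label{fda}
dU_j=\bi\Big[\frac{U_{j+1}-2U_j+U_{j-1}}{h^2}+\lambda|U_j|^2U_j\Big]dt+\bi U_j\sum_{k=1}^K\sqrt{\eta_k}\,e_k(jh)\circ d\beta_k,
\end{equation}
where $1\le j\le J$ and $U_0=U_{J+1}=0$. We consider it on the invariant sphere
\[
\mathcal S_h=\Big\{U\in\C^J:\ h\sum_j|U_j|^2=M\Big\}.
\]
This normalization, rather than the unit sphere of \cite{HWZ}, is the one consistent with the charge of \eqref{model}. For $F$ as in Theorem \ref{erg} and a Lipschitz function $G:\R\to\R$, put
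\[
f(u)=G\Big(\int_0^1F(u(x))dx\Big),\qquad f_h(U)=G\Big(h\sum_jF(U_j)\Big).
\]

\begin{tm}\label{num}
For any initial values $U(0)\in\mathcal S_h$ and any $u_0\in H_0^1$ of charge $M$,
\[
\lim_{h\to0}\lim_{T\to\infty}\frac1T\int_0^T\E f_h(U(t))dt=\lim_{T\to\infty}\frac1T\int_0^T\E f(u(t))dt=G(\bar F).
\]
\end{tm}

\begin{proof}
The second equality follows from Theorem \ref{erg}. We prove the first one in two steps.

\textbf{Step 1. The discrete invariant measure.} Unique ergodicity of the FDA is stated in \cite[Theorem 2.1]{HWZ}. We give a short independent argument, which also identifies the measure.

Let $V_0$ be the drift field of \eqref{fda} and $V_1,\dots,V_K$ the noise fields. The linear fields generate unitary flows, and the cubic field generates $U_j\mapsto e^{\bi\lambda|U_j|^2t}U_j$. So all these fields are divergence free for the uniform probability measure $\mu_h$ on $\mathcal S_h$, and $\mu_h$ is invariant.

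Let $E_{jl}$ be the matrix units and $R_j$ the linear field with matrix $\bi E_{jj}$. The matrix $(e_k(jh))_{j,k\le J}$ is invertible, so each $R_j$ is a linear combination of the noise fields. The cubic field commutes with every $R_j$. Hence $[R_j,[R_{j+1},V_0]]$ is a nonzero multiple of the linear field with matrix $\bi(E_{j,j+1}+E_{j+1,j})$. These fields and the $R_j$ generate $\mathfrak u(J)$, which spans every tangent space of $\mathcal S_h$.

By H\"ormander's theorem \cite{Ho}, any invariant probability measure has a smooth density $\varrho$ with respect to $\mu_h$, and $-V_0\varrho+\frac12\sum_kV_k^2\varrho=0$. Multiplying by $\varrho$ and integrating gives $V_k\varrho=0$ for $k\ge1$, and then $V_0\varrho=0$. All brackets therefore annihilate $\varrho$, so $\varrho=1$. By compactness and the Feller property, the inner limit in the theorem is $\int f_h\,d\mu_h$.

\textbf{Step 2. The limit $h\to0$.} Let $g_1,g_2,\dots$ be independent standard complex Gaussian variables. Then
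\[
U_j=\sqrt M\,g_j\Big(h\sum_{l\le J}|g_l|^2\Big)^{-1/2},\qquad1\le j\le J,
\]
has law $\mu_h$. By the law of large numbers, the measures $h\sum_j\delta_{U_j}$ converge a.s.\ to the law of $\cG(0)$, weakly and with fourth moments. Thus $h\sum_jF(U_j)\to\bar F$ a.s. Moreover
\[
\E\,h\sum_j|U_j|^4=hJ\cdot\frac{M^2}{h^2}\cdot\frac2{J(J+1)}=2M^2.
\]
So $h\sum_j|U_j|^4\to2M^2$ in $L^1$, by Scheff\'e's lemma. This gives uniform integrability, and $\int f_h\,d\mu_h\to G(\bar F)$.
\end{proof}

\begin{rk}
The three test functions in the experiments of \cite{HWZ} have the form $f_h$ once their sums are weighted by $h$. They correspond to $F(w)=|\Re w|^p+|\operatorname{Im}w|^p$ with $p=3$ or $4$. The agreement does not extend to the kinetic energy, which is at most $4M/h^2$ for \eqref{fda} and is asymptotic to $DMt$ for \eqref{model}.
\end{rk}

\section{Appendix}

\subsection{Proof of Lemma \ref{free}}

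For $n\ne0$, the sum in (i) is a Fourier series in $t$ with period $\pi/|n|$. By Parseval's identity, for every interval $I$,
\begin{equation}\label{per}
\int_I\Big|\sum_jb_jv_{j+n}\bar v_je^{-2\bi jnt}\Big|^2dt=\big(|I|+O(|n|^{-1})\big)\sum_j|b_jv_{j+n}v_j|^2.
\end{equation}
This proves (i). With $b_j=1$, the left side is the integral of the squared modulus of the $n$-th Fourier coefficient of $|e^{\bi t\Delta}v|^2$. Summing over $n$ gives
\[
\int_I\|e^{\bi t\Delta}v\|_4^4dt=|I|\Big(2M^2-\sum_j|v_j|^4\Big)+O\Big(\sum_j|v_j|^2\sum_{n\ne0}\frac{|v_{j+n}|^2}{|n|}\Big).
\]
The inner sum is at most $C\|\hat v\|_\infty$ by the Cauchy--Schwarz inequality, and (ii) follows.

For (iii), note that if $\|w\|^2=M$, then the $j$-th coefficient of $(|w|^2-2M)w$ is
\[
\sum_{p,q\ne0}w_{j+p}\bar w_{j+p+q}w_{j+q}-|w_j|^2w_j.
\]
In the time integral the term $(p,q)$ carries the phase $e^{2\bi pqt}$, so it gains a factor $C/|pq|$. Since $\sum|pq|^{-3/2}<\infty$, the squared norm of the cubic contribution is at most
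\[
C\|\hat v\|_\infty^4+C\sum_j\sum_{p,q\neq0}|pq|^{-1/2}|v_{j+p}v_{j+p+q}v_{j+q}|^2\le C\big(R^2\|\hat v\|_\infty^4+R^{-1/2}\big)
\]
for any $R\ge1$. Here we split the sum according to whether $\max(|p|,|q|)\le R$.

The function $c-\bar c$ is a uniform limit of trigonometric polynomials with mean zero. For a single mode $e^{\bi px}$, $p\neq0$, the squared norm of the time integral is at most
\[
C\sum_j\frac{|v_j|^2}{(1+|2pj+p^2|)^2}\le C\|\hat v\|_\infty^2.
\]
This proves (iii).

\subsection{Proof of Lemma \ref{apriori}}

Let $I=[t_0,t_0+\delta]$ with $\delta\le1$, and set $\|w\|_{S(I)}=\sup_{t\in I}\|w(t)\|+\delta^{-1/8}\|w\|_{L^4_I}$. In the computation of the $L^4$ norm above, use \eqref{per} for $|n|>\delta^{-1/2}$ and the trivial bound $\delta\|v\|^4$ for every other $n$. This gives the Zygmund--Bourgain estimate \cite{Zy,Bo93}
\begin{equation}\label{str1}
\|e^{\bi t\Delta}v\|_{S(I)}\le C\|v\|.
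\end{equation}
By duality and the Christ--Kiselev lemma \cite{CK},
\begin{equation}\label{str2}
\Big\|\int_{t_0}^te^{\bi(t-s)\Delta}w(s)ds\Big\|_{S(I)}\le C\delta^{1/8}\|w\|_{L^{4/3}_I}.
\end{equation}

Let $Z_I(t)=\bi\sum_k\int_{t_0}^te^{\bi(t-s)\Delta}\phi_ku(s)\,d\beta_k(s)$. As in \cite{BM}, regard $Z_I$ as an $L^4_I$-valued stochastic integral, with integrands $\bi\mathbf 1_{\{s<\cdot\}}e^{\bi(\cdot-s)\Delta}\phi_ku(s)$. By \eqref{str1} these have norms at most $C\delta^{1/8}\|\phi_k\|_\infty$. Apply the Burkholder inequality in $L^4_I$, and also in $L^2(\T)$ to the martingale $e^{-\bi t\Delta}Z_I(t)$. We get
\begin{equation}\label{str3}
\E\big[\|Z_I\|_{S(I)}^p\big|\cF_{t_0}\big]\le C_p\delta^{p/2}.
\end{equation}
The mild form of \eqref{circle} and \eqref{str2} give
\begin{equation}\label{rem}
\|u-e^{\bi(t-t_0)\Delta}u(t_0)\|_{S(I)}\le C\delta^{1/8}\|u\|_{L^4_I}^3+C\delta^{7/8}+\|Z_I\|_{S(I)}.
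\end{equation}

First take $\delta=1$ and $B=1+\|Z_I\|_{S(I)}$. For a subinterval $I'=[t_1,t_2]$ we have $Z_{I'}(t)=Z_I(t)-e^{\bi(t-t_1)\Delta}Z_I(t_1)$. Hence, pathwise and for all $I'$,
\[
\|u\|_{L^4_{I'}}\le CB+C|I'|^{1/4}\|u\|_{L^4_{I'}}^3.
\]
By continuity in $t_2$, $\|u\|_{L^4_{I'}}\le2CB$ whenever $|I'|$ is at most a small constant times $B^{-8}$. Thus $\|u\|_{L^4_I}^4\le CB^{12}$, and \eqref{str3} proves \eqref{L4}.

Now \eqref{short} follows from \eqref{rem}. On each grid interval $I$, \eqref{rem} also gives
\[
\|u-u^\delta\|_{L^4_I}^4\le C\big(\delta\|u\|_{L^4_I}^{12}+\delta^4+\delta^{1/2}\|Z_I\|_{S(I)}^4\big).
\]
Sum over the $2\pi/\delta$ intervals, and use $\sum_I\|u\|_{L^4_I}^{12}\le\|u\|_{L^4_{[t_0,t_0+2\pi]}}^{12}$ together with \eqref{L4} and \eqref{str3}. This proves \eqref{frozen}.

\subsection{Proof of Lemma \ref{high}}

The deterministic cubic equation conserves a functional $H_m(v)=\|\partial_x^mv\|^2+Q_m(v)$ of the following form \cite[Part I, Chapter I]{FT}. The term $Q_m$ is a finite linear combination of integrals of monomials. Each monomial has $r\ge2$ factors $v$, $r$ factors $\bar v$, and $2m+2-2r$ derivatives in total. After integration by parts, no factor carries more than $m-1$ derivatives.

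For $\|v\|^2=M$, the H\"older and Gagliardo--Nirenberg inequalities bound an integral with $2r$ such factors and $d$ derivatives by $C\|v\|_{H^m}^{(d+r-1)/m}$. Hence $|Q_m(v)|\le C(1+\|v\|_{H^m})^{2-1/m}$.

Replacing $v$ by $e^{\bi s\phi_k}v$ in $H_m$ amounts to replacing $\partial_xv$ by $(\partial_x+\bi s\phi_k')v$, and likewise for higher derivatives and conjugates, because the exponentials cancel. Each power of $s$ thus removes at least one derivative from $v$ or $\bar v$. Therefore
\[
|X_k^qH_m(v)|\le C\|\phi_k\|_{C^m}^q(1+\|v\|_{H^m})^{2-q/m},\qquad q=1,2.
\]
Let $\tau_R$ be the first time at which the local $H^m$ solution has norm at least $R$, and put $Y=\E\sup_{t\le T\wedge\tau_R}(1+\|u\|_{H^m})^2<\infty$. By \eqref{ito} and the Burkholder and Jensen inequalities,
\[
Y\le C\big(1+TY^{1-1/m}+T^{1/2}Y^{1-1/(2m)}\big).
\]
So $Y\le CT^m$, uniformly in $R$. Letting $R\to\infty$ shows that the solution stays in $H^m$ and proves the lemma.

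\end{document}
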